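\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{A two-dimensional Artin group that is not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a two-dimensional Artin group, on ten generators, that does not act geometrically on any $\CAT(0)$ space.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set $S$ and labels $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for distinct $s,t\in S$. The \emph{Artin group} $A_S$ is generated by $S$, with one relation
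$$\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}$$
for each finite label. It is \emph{two-dimensional} if any three distinct generators satisfy
$$\frac1{m_{st}}+\frac1{m_{tr}}+\frac1{m_{sr}}\leq 1.$$
A group is \emph{$\CAT(0)$} if it acts \emph{geometrically}, that is, properly and cocompactly by isometries, on a proper $\CAT(0)$ space.

Charney asked which Artin groups are $\CAT(0)$ \cite[Problem~4]{Ch}, and it was conjectured that all of them are, see \cite{Ha}. The two-dimensional ones have been a principal test case. They have finite $2$-dimensional classifying spaces, and their modified Deligne complexes are $\CAT(0)$ \cite{CD1,CD2}. Brady and McCammond \cite{BM} proved the conjecture for a class including the three-generator groups with all labels $\geq 3$. Brady and Crisp \cite{BC} proved it for all but finitely many of the remaining three-generator groups, and found that a space of dimension $3$ is sometimes needed. Haettel \cite{Ha} proved it when all labels are $\geq 5$. For an arbitrary two-dimensional Artin group, Huang and Osajda \cite{HO} constructed a geometric action on a complex in which every loop bounds a $\CAT(0)$ disc diagram.

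The general conjecture was recently refuted by OpenAI \cite{O}. That counterexample has $116$ generators, and its obstruction is produced by braid groups on $40$ strands, which contain free abelian groups of large rank. It leaves the two-dimensional case open. Here we show that the conjecture fails already in dimension two. A \emph{$3$-flat} is an isometrically embedded copy of the Euclidean space $\R^3$.

\begin{theoremalph}
\label{thm:main}
Let $A_S$ be a two-dimensional Artin group and let $n>1$ be odd. Suppose that $S$ contains distinct elements $t$ and $s_i$, for $i\in\Z/n$, such that for every~$i$:
\begin{enumerate}[(i)]
\item $m_{ts_i}=4$ and $m_{s_is_{i+1}}=2$,
\item there are distinct $r,r'\in S-\{s_i,s_{i+1}\}$ with $m_{s_{i+1}r}=m_{rr'}=m_{r's_i}=2$, and
\item $s_i$ is conjugate to $t$ in $A_S$.
\end{enumerate}
Then $A_S$ is not $\CAT(0)$. Moreover, if a group containing $A_S$ acts geometrically on a proper $\CAT(0)$ space, then that space contains a $3$-flat.
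\end{theoremalph}

There is no restriction on the dimension of the space, and it need not be a complex.

\begin{exa}
\label{exa:ten}
Let $S=\{t,q,s_1,\ldots,s_5,r_1,r_3,r_5\}$, with indices taken modulo~$5$. Set
$$m_{ts_i}=4,\qquad m_{s_is_{i+1}}=m_{r_js_{j\pm1}}=2,\qquad m_{qt}=m_{qs_i}=5,$$
and let all other labels be $\infty$. A triple of generators with no infinite label has labels $\{2,4,4\}$, $\{2,5,5\}$ or $\{4,5,5\}$, so $A_S$ is two-dimensional. The quadruples $s_{j-1},s_j,s_{j+1},r_j$ give (ii). Condition (iii) holds since generators joined by an odd label are conjugate. Thus $A_S$ is not $\CAT(0)$.
\end{exa}

The obstruction lies in the shapes of the flats stabilised by abelian subgroups. Let $G$ act geometrically on a proper $\CAT(0)$ space, and denote by $|g|$ the translation length of $g\in G$. We call $(g,h)$ a \emph{flat pair} if $\langle g,h\rangle\cong\Z^2$. By the Flat Torus Theorem \cite[Thm~II.7.1]{BH}, such $g$ and $h$ act on a Euclidean plane by translations along independent vectors. If $\angle(g,h)$ is the angle between these vectors, then the \emph{tilt} of the pair is
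$$\theta(g,h)=\tfrac{\pi}{2}-\angle(g,h)\in\left(-\tfrac\pi2,\tfrac\pi2\right).$$
Theorem~\ref{thm:main} will follow from a statement about a single three-generator group.

\begin{theoremalph}
\label{thm:triangle}
Let $G$ act geometrically on a proper $\CAT(0)$ space without $3$-flats. Suppose that $G$ contains the Artin group $A_T$, where $T=\{s_1,s_2,t\}$, $m_{s_1t}=m_{s_2t}=4$ and $m_{s_1s_2}=2$. Let $z_i=(s_it)^2$. If $|s_1|=|s_2|=|t|$ and $\theta(s_1,s_2)=0$, then for $i=1$ or $i=2$ we have
$$|\theta(t,z_i)|+|\theta(s_i,z_i)|>\tfrac\pi4.$$
\end{theoremalph}

Martin and Przytycki classified the abelian subgroups of two-dimensional Artin groups \cite{MP}. Their list shows that $A_T$ has copies of $\Z^2$ that do not come from the centralisers of generators or from dihedral subgroups. These involve the elements $s_1ts_2t$ and $s_1ts_1s_2ts_2$, see cases (c) and (d) of their second main theorem. The same two elements drive the proof of Theorem~\ref{thm:triangle}.

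Our two geometric tools are not new. The first is the translation homomorphism of a centraliser, which was applied to the $4$-strand braid group by Crisp and Paoluzzi \cite{CP}. The second is the principle that a cycle of flat sectors has total angle at least $2\pi$, used by Crisp \cite{Cr} for spaces of dimension~$2$. The two are combined, for spaces of any dimension, in \cite{O}. There, large braid groups force six particular angles in the Artin group with labels $\{3,3,3\}$ to be small. In dimension two such braid groups are not available. Instead we show that a system of several cycles and relations, all within $A_T$, is inconsistent.

We do not decide whether Artin groups with all labels $\geq3$ are $\CAT(0)$, or whether the group in Example~\ref{exa:ten} has a $\CAT(0)$ subgroup of finite index.

\smallskip

\noindent\textbf{Organisation of the article.} Section~\ref{sec:tilts} contains the two geometric tools. In Section~\ref{sec:triangle} we find the relations and cycles in $A_T$, and reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:triangle}. Section~\ref{sec:estimates} contains an elementary estimate and the proof of Theorem~\ref{thm:triangle}.

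\section{Tilts and cycles}
\label{sec:tilts}

In this section $G$ acts geometrically on a proper $\CAT(0)$ space $X$. The Tits boundary $\partial_TX$ is a $\CAT(1)$ space \cite[Thm~II.9.20]{BH}. An element $g\in G$ of infinite order is hyperbolic, and we denote by $g^+\in\partial_TX$ the attracting endpoint of its axes. For a flat pair, $\angle(g,h)$ is the Tits distance between $g^+$ and $h^+$, so it does not depend on the choice of a plane. The tilt is symmetric, it is invariant under simultaneous conjugation, and $\theta(g^{-1},h)=-\theta(g,h)$.

\begin{lem}
\label{lem:balance}
Suppose that $g^k=h_1\cdots h_n$, where each $(g,h_j)$ is a flat pair. Then
$$k|g|=\sum_{j=1}^n|h_j|\sin\theta(g,h_j).$$
\end{lem}

Note that the $h_j$ are not required to commute with each other.

\begin{proof}
By \cite[Thm~II.6.8]{BH}, the union of the axes of $g$ splits as $Y\times\R$. The centraliser of $g$ preserves this splitting and acts on the factor $\R$ by translations. This gives a homomorphism $\tau$ from the centraliser to $\R$, with $\tau(g)=|g|$. A plane on which $\langle g,h_j\rangle$ acts by translations is a union of axes of $g$. Hence $\tau(h_j)$ is the component of the translation vector of $h_j$ in the direction of $g$, which is $|h_j|\sin\theta(g,h_j)$.
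\end{proof}

\begin{defin}
A \emph{cycle} in a group is a sequence $(g_1,\ldots,g_n)$, indexed modulo~$n$, such that all the \emph{edge groups} $\langle g_i,g_{i+1}\rangle$ are isomorphic to $\Z^2$, and some edge group has cyclic (possibly trivial) intersection with each of the other $n-1$.
\end{defin}

We need the following result of Kleiner.

\begin{thm}[{\cite[Thms~A and~C]{K}}]
\label{thm:kleiner}
Let $X$ be a proper $\CAT(0)$ space with cocompact isometry group and without $3$-flats. Then every compact subset of $\partial_TX$ has topological dimension $\leq1$.
\end{thm}

\begin{lem}
\label{lem:cycle}
Suppose that $X$ has no $3$-flats, and let $(g_1,\ldots,g_n)$ be a cycle in $G$. Then for any signs $\varepsilon_i=\pm1$ with $\varepsilon_1\cdots\varepsilon_n=1$ we have
$$\sum_{i=1}^n\varepsilon_i\,\theta(g_i,g_{i+1})\leq(n-4)\tfrac\pi2.$$
In particular, if $n=4$, then all four tilts vanish.
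\end{lem}

\begin{proof}
Inverting one $g_i$ preserves the edge groups and changes the signs of two consecutive tilts. We can thus assume that all $\varepsilon_i=1$, and we must show that $\sum\angle(g_i,g_{i+1})\geq2\pi$.

Let $F_i$ be a plane on which $H_i=\langle g_i,g_{i+1}\rangle$ acts by translations. Let $I_i$ be the arc of length $\angle(g_i,g_{i+1})$ joining $g_i^+$ to $g_{i+1}^+$ in the circle $\partial F_i\subset\partial_TX$. The arcs $I_i$ form a loop $\lambda$, whose image we call $\Lambda$. Say that $H_1\cap H_i$ is cyclic for all $i\neq1$.

We claim that for $i\neq 1$ the set $\partial F_1\cap\partial F_i$ has at most two points. Fix $x\in F_1$. A ray from $x$ to a point of this set stays at bounded distance from both $H_1x$ and $H_ix$. Since the action is proper, the ray stays at bounded distance from $(H_1\cap H_i)x$. That orbit is contained in a line of $F_1$, which justifies the claim.

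Consequently, some open subarc $J\subset I_1$ is disjoint from all the other $I_i$. Collapsing $\Lambda-J$ to a point gives a continuous map $f\colon\Lambda\to S^1$ such that $f\circ\lambda$ has degree $\pm1$.

Suppose that $\lambda$ has length $<2\pi$. Then $\Lambda$ lies in the open ball of radius $\pi$ about~$g_1^+$, which is contractible since $\partial_TX$ is $\CAT(1)$. Thus $\lambda$ is null-homotopic in a compact set $C\subset\partial_TX$. By Theorem~\ref{thm:kleiner}, we have $\dim C\leq1$, so every map to $S^1$ from a closed subset of $C$ extends over $C$ \cite[Thm~VI.4]{HW}. Extending $f$, we see that $f\circ\lambda$ has degree~$0$, which is a contradiction.

Finally, let $n=4$. Adding the inequalities for the four choices of signs with a prescribed $\varepsilon_i$ gives $\varepsilon_i\theta(g_i,g_{i+1})\leq0$. This holds for both values of $\varepsilon_i$.
\end{proof}

The next lemma is standard.

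\begin{lem}
\label{lem:noflats}
If $G$ is a two-dimensional Artin group, then $X$ has no $3$-flats.
\end{lem}

\begin{proof}
By \cite{CD1,CD2}, the group $G$ acts freely and cocompactly on a contractible simplicial complex $E$ of dimension $\leq2$. This complex is uniformly contractible and quasi-isometric to $X$. A $3$-flat in $X$ would thus give a quasi-isometric embedding $\R^3\to E$. We can make it continuous by extending over the skeleta of the cubical grid. The preimages of the open stars of the vertices of $E$ then form a uniformly bounded open cover of $\R^3$ of multiplicity $\leq3$. This contradicts Lebesgue's covering theorem.
\end{proof}

\section{The triangle group}
\label{sec:triangle}

Let $A_T$ be as in Theorem~\ref{thm:triangle}. For $i=1,2$, the relation of length $4$ says that $s_i$ commutes with $ts_it$, and also that $t$ commutes with $s_its_i$. We write $g^t=t^{-1}gt$, and we set
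$$s_3=(ts_1ts_2)^{-1},\qquad z_i=(s_it)^2\quad\text{for }i=1,2,3.$$

\begin{lem}
\label{lem:relations}
For $i=1,2,3$, the element $z_i$ commutes with $s_i$ and with $t$. Any two consecutive terms of the sequence $s_3,s_1,s_2,s_3^t,s_1^t,s_2^t$ commute. Furthermore,
$$t^2=z_3z_1z_2,\qquad s_1=z_1s_2s_3,\qquad s_2=s_1z_2s_3^t,\qquad s_3=z_3s_1(ts_2t^{-1}).$$
\end{lem}

\begin{proof}
The first assertion is clear for $i=1,2$. We have $s_3t=(s_1ts_2)^{-1}$, and so
$$z_3^{-1}=s_1ts_2s_1ts_2=(s_1ts_1)(s_2ts_2)=z_1z_2t^{-2}.$$
This proves the first relation and shows that $z_3$ commutes with $t$. Since $z_3$ commutes with $s_3t$, it also commutes with $s_3$.

Next, $s_1$ commutes with both factors of $s_3^{-1}=(ts_1t)s_2$, and $s_2$ commutes with both factors of $(s_3^t)^{-1}=s_1(ts_2t)$. Together with $s_1s_2=s_2s_1$ and conjugation by $t$, this gives the second assertion. The same formulas give $z_1s_2=s_1s_3^{-1}$ and $s_1z_2=s_2(s_3^t)^{-1}$. The last relation follows from $z_3=s_3t(s_1ts_2)^{-1}=s_3(ts_2^{-1}t^{-1})s_1^{-1}$.
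\end{proof}

\begin{lem}
\label{lem:cycles}
Let $p=s_1ts_1$. The following sequences are cycles in $A_T$:
\begin{align*}
P_0&=(t,z_1,s_1,s_2,z_2), & Q_1&=(z_1,s_1,s_2,s_3^t,s_1^t),\\
P_1&=(t,z_1,s_1,s_3,z_3), & Q_2&=(z_2,s_2,s_3^t,s_1^t,s_2^t),\\
P_2&=(t,z_2,s_2,s_3^t,z_3), & Q_3&=(z_3,s_3,s_1,s_2,s_3^t),
\end{align*}
$$R=(t,\ z_3,\ s_3,\ s_1z_3s_1^{-1},\ ps_3p^{-1},\ pz_3p^{-1}).$$
Among the six unordered pairs of consecutive terms of $R$, two are conjugate to $\{t,z_3\}$ and four are conjugate to $\{s_3,z_3\}$.
\end{lem}

\begin{proof}
In the six pentagons, consecutive terms commute by Lemma~\ref{lem:relations}. The rational abelianisation of $A_T$ is $\Q^3$, with basis $[s_1],[s_2],[t]$, and we have
$$[s_1]+[s_2]+[s_3]+2[t]=0,\qquad [z_i]=2[s_i]+2[t].$$
Hence the six pairs chosen from $[t],[s_1],[s_2],[s_3]$ span six distinct planes. A pair of consecutive terms containing $z_i$ spans the plane of $[t],[s_i]$. Any other pair of consecutive terms spans the plane of some $[s_i],[s_j]$. In particular, all the edge groups are isomorphic to $\Z^2$ and embed in $\Q^3$. In each pentagon some plane of the second kind occurs exactly once, and the corresponding edge group has cyclic intersection with the others.

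We now turn to $R$. Recall that $s_1$ commutes with $s_3$, and that $t$ commutes with $z_3$ and $p$. The pairs of consecutive terms of $R$ are therefore, in order: $\{t,z_3\}$, the conjugates of $\{s_3,z_3\}$ by $1$, $s_1$, $s_1t$ and $p$, and the conjugate of $\{t,z_3\}$ by $p$. It remains to check that $H=\langle t,z_3\rangle$ is not commensurable with any of the other five edge groups.

Let $A_T$ act on $\R^2$ through the reflections
$$s_1(x,y)=(-x,y),\qquad s_2(x,y)=(x,1-y),\qquad t(x,y)=(y,x).$$
Then $s_3$ and $z_3$ act as the translations by $(0,1)$ and $(1,1)$, and $p(x,y)=(-y,-x)$. The image of $\langle s_3,z_3\rangle$ is $\Z^2$, while the image of $H$ is virtually cyclic. This deals with four of the edge groups. If $H$ were commensurable with $pHp^{-1}$, then we would have $pz_3^kp^{-1}\in H$ for some $k\neq0$. Since $H$ embeds in the abelianisation, this would give $pz_3^kp^{-1}=z_3^k$. But $p$ reverses the vector $(1,1)$.
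\end{proof}

\begin{rem}
The group $A_T$ has finite index in the mapping class group of the five-punctured sphere \cite{CC}. From that point of view, the relations of Lemma~\ref{lem:relations} are lantern relations, and the cycles of Lemma~\ref{lem:cycles} are pentagons and a hexagon in the curve graph. We will not use this description.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:triangle}]
By Lemma~\ref{lem:noflats}, it suffices to prove the second assertion. Suppose that a group containing $A_S$ acts geometrically on a proper $\CAT(0)$ space without $3$-flats. By \cite[Thm~4.13]{L}, every subset of $S$ generates in $A_S$ the Artin group given by its own labels. In this proof $s_i$, for $i\in\Z/n$, are the generators from Theorem~\ref{thm:main}, and we set
$$\omega_i=\big|\theta\big(t,(s_it)^2\big)\big|+\big|\theta\big(s_i,(s_it)^2\big)\big|.$$

Fix $i$, and let $r,r'$ be as in (ii). Since $A_S$ is two-dimensional, we have $m_{s_ir}=m_{s_{i+1}r'}=\infty$. Thus $s_i,s_{i+1},r,r'$ generate a product of two free groups of rank $2$, whose abelianisation shows that $(s_i,s_{i+1},r,r')$ is a cycle. By Lemma~\ref{lem:cycle}, we have $\theta(s_i,s_{i+1})=0$.

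By (i), the elements $s_i,s_{i+1},t$ generate a copy of $A_T$. Apply Lemma~\ref{lem:cycle} to its cycle $P_0$. One of the five tilts vanishes, so the signs of the other four can be chosen freely, and we obtain $\omega_i+\omega_{i+1}\leq\frac\pi2$. On the other hand, $|s_i|=|s_{i+1}|=|t|$ by~(iii). Theorem~\ref{thm:triangle} then gives $\max\{\omega_i,\omega_{i+1}\}>\frac\pi4$.

Hence for every $i\in\Z/n$ exactly one of $\omega_i,\omega_{i+1}$ exceeds $\frac\pi4$. This is impossible, since $n$ is odd.
\end{proof}

\section{Estimates}
\label{sec:estimates}

Lemmas~\ref{lem:balance} and~\ref{lem:cycle} will turn a counterexample to Theorem~\ref{thm:triangle} into a solution of the following system. Here the index $i$ takes the values $1,2$.

\begin{prop}
\label{prop:system}
There are no $\alpha_i,\beta_i,\gamma_i,\alpha,\beta\in(-\frac\pi2,\frac\pi2)$ and $c,d>0$, with both $Z_i=\sin\alpha_i+\sin\beta_i$ positive, that satisfy the equations
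\begin{align}
1&=2Z_i\sin\beta_i+c\sin\gamma_i,\tag{E1}\label{E1}\\
2&=2Z_1\sin\alpha_1+2Z_2\sin\alpha_2+d\sin\alpha,\tag{E2}\label{E2}\\
c&=d\sin\beta+\sin\gamma_1+\sin\gamma_2,\tag{E3}\label{E3}\\
d&=2\sin\alpha+2c\sin\beta,\tag{E4}\label{E4}
\end{align}
and the inequalities
\begin{align}
|\alpha_i|+|\beta_i|&\leq\tfrac\pi4,\tag{I1}\label{I1}\\
\alpha_i+\beta_i+\gamma_i+\alpha+\beta&\leq\tfrac\pi2,\tag{I2}\label{I2}\\
2\max\{|\beta_1|,|\beta_2|,|\beta|\}+\gamma_1+\gamma_2&\leq\tfrac\pi2,\tag{I3}\label{I3}\\
\alpha+2\beta&\leq\tfrac\pi2.\tag{I4}\label{I4}
\end{align}
\end{prop}

\begin{proof}
Suppose that we are given a solution.

\smallskip
\noindent\textbf{Step 1.} \emph{We have $\gamma_1,\gamma_2,\alpha\geq0$.}
\smallskip

By \eqref{I1},
$$\cos\beta_i-|\sin\beta_i|=\sqrt2\sin\left(\tfrac\pi4-|\beta_i|\right)\geq\sqrt2\,|\sin\alpha_i|.$$
Therefore
\begin{equation}
\label{eq:Zcos}
Z_i\leq\cos\beta_i,\quad\text{with equality only if }\alpha_i=0\text{ and }\beta_i=\tfrac\pi4.
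\end{equation}
In particular $2Z_i\sin\beta_i\leq\sin2|\beta_i|\leq1$. Interchanging the roles of $\alpha_i$ and $\beta_i$ gives $2Z_i\sin\alpha_i\leq1$. Step~1 now follows from \eqref{E1} and \eqref{E2}.

\smallskip

For the rest of the proof we set
$$\gamma=\tfrac12(\gamma_1+\gamma_2),\qquad\delta=\tfrac\pi4-\gamma,\qquad\sigma=\sin\gamma_1+\sin\gamma_2,$$
$$u=\alpha+\beta,\qquad v_i=\alpha_i+\beta_i.$$
By \eqref{I3}, we have $|\beta_i|,|\beta|\leq\delta$, so $\gamma,\delta\in[0,\frac\pi4]$. We also have $0\leq\sigma\leq2\sin\gamma$, and $\sigma=2\sin\gamma$ only if $\gamma_1=\gamma_2$. Since $Z_i>0$, we have $0<v_i\leq\frac\pi4$.

\smallskip
\noindent\textbf{Step 2.} \emph{We have $\beta>0$.}
\smallskip

Suppose that $\beta\leq0$. Then $0<c\leq\sigma$ by \eqref{E3}, so $\gamma>0$ and $\delta<\frac\pi4$. Adding the two equations \eqref{E1} gives
\begin{align*}
2&=2Z_1\sin\beta_1+2Z_2\sin\beta_2+c\sigma\\
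&\leq\sin2|\beta_1|+\sin2|\beta_2|+\sigma^2\leq2\sin2\delta+4\sin^2\gamma=2.
\end{align*}
Thus equality holds in every term. It follows that $c=\sigma$, so $\beta=0$. It also follows that $\gamma_1=\gamma_2$, that $|\beta_i|=\delta$, and that $2Z_i\sin\beta_i=\sin2|\beta_i|$. Since $\delta<\frac\pi4$, the inequality in \eqref{eq:Zcos} is strict, and so the last equality forces $\beta_i=0$. Hence $\delta=0$, $\gamma_i=\frac\pi4$ and $\alpha_i=v_i>0$.

Now \eqref{E4} reads $d=2\sin\alpha$, so $\alpha>0$, and \eqref{E2} reads
$$\sin^2\alpha_1+\sin^2\alpha_2+\sin^2\alpha=1.$$
However, $\alpha_i+\alpha\leq\frac\pi4$ by \eqref{I2}. Thus $\sin^2\alpha_1+\sin^2\alpha\leq\sin^2(\alpha_1+\alpha)\leq\frac12$ and $\sin^2\alpha_2<\frac12$, which is a contradiction.

\smallskip
\noindent\textbf{Step 3.} \emph{We have}
\begin{equation}
\label{eq:key}
Z_1^2+Z_2^2+\Psi(\gamma,u)>2,\quad\text{where}\quad\Psi(\gamma,u)=\tan\gamma+\frac{1-\cos u}{\cos\gamma}+\sin^2u.
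\end{equation}

Adding \eqref{E2} to the two equations \eqref{E1} gives $Z_1^2+Z_2^2+h=2$, where $h=\frac12(c\sigma+d\sin\alpha)$. We must show that $h<\Psi(\gamma,u)$. If $\beta=\frac\pi4$, then $\gamma=\alpha=0$ by \eqref{I3} and \eqref{I4}, so $h=0$ and we are done. Otherwise $\cos2\beta>0$. From \eqref{E3} and \eqref{E4} we get
$$c\cos2\beta=\sigma+2\sin\alpha\sin\beta,\qquad d\cos2\beta=2\sin\alpha+2\sigma\sin\beta,$$
and hence
$$h=\frac{\sigma}{\cos2\beta}\left(\frac\sigma2+2\sin\alpha\sin\beta\right)+\frac{\sin^2\alpha}{\cos2\beta}.$$
We have $\sigma\cos\gamma\leq\sin2\gamma=\cos2\delta\leq\cos2\beta$. We also have $\frac\sigma2\leq\sin\gamma$ and $2\sin\alpha\sin\beta=\cos(\alpha-\beta)-\cos u\leq1-\cos u$. The first summand of $h$ is thus at most $\tan\gamma+\frac{1-\cos u}{\cos\gamma}$. By \eqref{I4},
$$\sin\alpha=\sin(\alpha+2\beta)\cos2\beta-\cos(\alpha+2\beta)\sin2\beta\leq\sin(\alpha+2\beta)\cos2\beta.$$
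So the second summand is at most $\sin\alpha\sin(\alpha+2\beta)=\sin^2u-\sin^2\beta$. By Step~2 this is strictly less than $\sin^2u$, which proves Step~3.

\smallskip

To contradict \eqref{eq:key}, we bound $Z_i$ from above. From $Z_i=2\sin\frac{v_i}2\cos\frac{\alpha_i-\beta_i}2$ we obtain
\begin{align}
Z_i^2&\leq2(1-\cos v_i),\label{eq:Z1}\\
Z_i^2&=\sin^2v_i+2(1-\cos v_i)\sin\alpha_i\sin\beta_i\leq\sin^2v_i+\sqrt2\,\delta\,(1-\cos v_i).\label{eq:Z2}
\end{align}
In \eqref{eq:Z2} we used $|\alpha_i|\leq\frac\pi4$ and $|\beta_i|\leq\delta$. Both upper bounds are convex functions of $v_i\in[0,\frac\pi4]$ that vanish at $0$.

\smallskip
\noindent\textbf{Step 4.} \emph{Inequality \eqref{eq:key} fails if $u\geq\frac\pi4$.}
\smallskip

Let $w=\frac\pi2-u$. By \eqref{I2}, we have $v_i+\gamma_i\leq w$. Hence $0<v_i\leq w\leq\frac\pi4$, $\gamma\leq w$, and $v_1+v_2\leq2(w-\gamma)$. By \eqref{eq:Z1} and convexity, $Z_i^2\leq2(1-\cos w)\frac{v_i}w$. Thus the left side of \eqref{eq:key} is at most
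$$4(1-\cos w)\left(1-\frac\gamma w\right)+\tan\gamma+\frac{1-\sin w}{\cos\gamma}+\cos^2w.$$
For fixed $w$ this is a convex function of $\gamma\in[0,w]$, so it suffices to bound it by $2$ at the endpoints. At $\gamma=0$ it equals
$$2-\sin w\left(1-(3-\cos w)\tan\tfrac w2\right),$$
and $(3-\cos w)\tan\frac w2\leq(3-\frac1{\sqrt2})(\sqrt2-1)<1$. At $\gamma=w$ it equals $\frac1x+x^2$, where $x=\cos w\in[\frac1{\sqrt2},1]$. This is a convex function of $x$, with values $\sqrt2+\frac12$ and $2$ at the endpoints, so it is at most $2$.

\smallskip
\noindent\textbf{Step 5.} \emph{Inequality \eqref{eq:key} fails if $u\leq\frac\pi4$.}
\smallskip

Let $K=\min\{1+\delta,\frac65\}$. At $v_i=\frac\pi4$, the upper bounds in \eqref{eq:Z1} and \eqref{eq:Z2} take the values $2-\sqrt2<\frac35$ and $\frac12+(\sqrt2-1)\delta\leq\frac12(1+\delta)$. By convexity, $Z_i^2\leq\frac2\pi Kv_i$. We have $v_1+v_2\leq\frac\pi2$, and \eqref{I2} gives $v_1+v_2\leq\frac\pi2-2(u-\delta)$. Thus the left side of \eqref{eq:key} is at most
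$$F(u)=K\left(1-\tfrac4\pi\max\{0,u-\delta\}\right)+\Psi(\gamma,u).$$
For fixed $\gamma$, the function $F$ is increasing on $[0,\delta]$ and convex on $[\delta,\frac\pi4]$. It therefore suffices to show that $F(\frac\pi4)\leq2$ and $F(\delta)\leq2$.

Firstly,
$$F\left(\tfrac\pi4\right)\leq\frac65\left(1-\frac{4\gamma}\pi\right)+\tan\gamma+\frac{1-\frac1{\sqrt2}}{\cos\gamma}+\frac12.$$
The right side is convex in $\gamma\in[0,\frac\pi4]$. Its values at the endpoints are $\frac{27}{10}-\frac1{\sqrt2}$ and $\sqrt2+\frac12$, and both are less than $2$.

Secondly, $\cos\gamma=\frac1{\sqrt2}(\cos\delta+\sin\delta)\geq\sqrt2\sin\delta$ and $1-\cos\delta=\sin\delta\tan\frac\delta2$. Hence $F(\delta)\leq K+\psi(\delta)$, where
$$\psi(\delta)=\tan\left(\tfrac\pi4-\delta\right)+\tfrac1{\sqrt2}\tan\tfrac\delta2+\sin^2\delta.$$
The function $\psi$ is convex on $[0,\frac\pi4]$. Since $\tan\frac15>\frac15$, we have $\tan(\frac\pi4-\frac15)<\frac23$, and so
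$$\psi(0)=1,\qquad\psi\left(\tfrac15\right)<\tfrac23+\tfrac2{25}+\tfrac1{25}<\tfrac45,\qquad\psi\left(\tfrac\pi4\right)=\tfrac32-\tfrac1{\sqrt2}<\tfrac45.$$
Consequently $\psi(\delta)\leq1-\delta$ on $[0,\frac15]$ and $\psi(\delta)\leq\frac45$ on $[\frac15,\frac\pi4]$. In both cases $K+\psi(\delta)\leq2$, which completes Step~5 and the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Suppose that the conclusion fails. Rescale the metric so that $|s_1|=|s_2|=|t|=1$. With the notation of Section~\ref{sec:triangle}, and for $i=1,2$, let
\begin{align*}
\alpha_i&=\theta(t,z_i), & \alpha&=\theta(t,z_3), & \gamma_1&=\theta(s_1,s_3), & c&=|s_3|,\\
\beta_i&=\theta(s_i,z_i), & \beta&=\theta(s_3,z_3), & \gamma_2&=\theta(s_2,s_3^t), & d&=|z_3|.
\end{align*}
All these pairs are flat by Lemma~\ref{lem:cycles}. Conjugating by $t^{\pm1}$ shows that $\theta(s_j^t,z_j)=\theta(s_j,z_j)$ for $j=1,2,3$, and that
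$$\theta(s_1^t,s_3^t)=\gamma_1,\qquad\theta(ts_2t^{-1},s_3)=\gamma_2,\qquad\theta(s_1^t,s_2^t)=\theta(s_1,s_2)=0.$$

We first apply Lemma~\ref{lem:balance} to the relations $z_j=s_jts_jt$. For $j=1,2$ this gives $|z_j|=2(\sin\alpha_j+\sin\beta_j)=2Z_j$, so in particular $Z_j>0$. For $j=3$ it gives \eqref{E4}. We then apply it to the four relations of Lemma~\ref{lem:relations}. The first gives \eqref{E2}, the second and third give \eqref{E1}, and the fourth gives \eqref{E3}.

Inequality \eqref{I1} is the failure of the conclusion. The remaining inequalities come from Lemma~\ref{lem:cycle}, applied to the cycles of Lemma~\ref{lem:cycles}. For $i=1,2$, the tilts along $P_i$ are $\alpha_i,\beta_i,\gamma_i,\beta,\alpha$, which gives \eqref{I2}. The tilts along $Q_j$ are $0,\gamma_1,\gamma_2$ and two copies of $\theta(s_j,z_j)$. Since we may change the signs of both copies simultaneously, this gives \eqref{I3}. Finally, the cycle $R$ gives $2\alpha+4\beta\leq\pi$, which is \eqref{I4}.

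This contradicts Proposition~\ref{prop:system}.
\end{proof}

\end{document}
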